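\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\A}{\mathcal A}
\newcommand{\cD}{\mathscr D}
\newcommand{\cL}{\mathcal L}
\newcommand{\bD}{\mathbf D}
\newcommand{\VD}{\mathbb D}
\newcommand{\sT}{\mathsf T}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\IC}{IC}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}
\title[The Kazhdan--Lusztig--Vogan algorithm for spherical subgroups]{On the Kazhdan--Lusztig--Vogan algorithm for spherical subgroups}
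\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group and $H$ a closed subgroup with finitely many orbits on the flag variety. If $H$ is a Borel subgroup or a symmetric subgroup, the characters of the irreducible $(\g,H)$-modules are given by the algorithms of Kazhdan--Lusztig and Lusztig--Vogan. We give such an algorithm for every $H$ and every rational infinitesimal character. Its only input is the weak order graph of the orbits together with their weight lattices. The main point is that Verdier duality on the Hecke module of $H$ is determined by the usual commutation rule and one explicit further relation, imposed on a class of ``dominant'' orbits. The algorithm also computes the local intersection cohomology of all $H$-orbit closures.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group with Lie algebra $\g$. Passing to a finite cover, we assume that its derived group is simply connected. Fix a Borel subgroup $B=TU$. Let $\Lambda$ be the character lattice of $T$ and $(W,S)$ the Weyl group, with length function $\ell$ and longest element $w_0$. For $J\subseteq S$ let $P_J$ be the standard parabolic subgroup and $w_J$ the longest element of $\langle J\rangle$. We write $\alpha_s$ for the simple root of $s\in S$, and call the fibres of $G/B\to G/P_s$ the \emph{$s$-lines}. Let $H\subseteq G$ be a \emph{spherical} subgroup, that is, a closed subgroup whose set $V$ of orbits on $G/B$ is finite. It need not be connected or reductive.

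\begin{dfn}\label{lattice}
Let $O\in V$ and $x=gB\in O$. We denote by $D(O)$ the image of $g^{-1}H_xg$ in $B/U=T$; it depends only on $O$. The \emph{weight lattice} $\Lambda(O)\subseteq\Lambda$ is the group of characters trivial on $D(O)$. Its rank is the \emph{rank} of $O$.
\end{dfn}

\begin{dfn}\label{datum}
We say that $s$ \emph{raises} $O$ if $O$ is not dense in the $s$-lines which it meets. The \emph{orbit datum} of $H$ consists of the set $V$, the dimension and the weight lattice of each orbit, and, for each $s\in S$, the partition of $V$ according to the image in $G/P_s$.
\end{dfn}

Raising generates the weak order of Richardson and Springer \cite{RS}; see \cite{Kn,Bri} for general $H$. If $H$ is symmetric, then $V$ maps to a set $I_\ast$ of twisted involutions in $W$, and chains of raisings give reduced $I_\ast$-expressions. Hu and Zhang \cite{HZ} found the braid relations for these expressions in types $B$ and $D$ with $\ast=\mathrm{id}$, and Hansson and Hultman \cite{HH} treated all Coxeter groups. The motivation in \cite{HZ} was the Hecke module on involutions of \cite{LV2,Lu}. Modules of this kind matter because they have a bar operator and a canonical basis which can be computed, and which yield irreducible characters. The two basic instances are the theorems of Kazhdan and Lusztig \cite{KL1,KL2} for $H=B$, and of Lusztig and Vogan \cite{LV1,Vo} for symmetric $H$.

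In this paper we prove the corresponding theorem for all spherical subgroups. The classical algorithms work upwards in the weak order, starting from parameters whose duals are evident. For general $H$ this starting point is missing, since an orbit which is minimal in the weak order can have a singular closure (Example \ref{luna}). We compute the rows of the matrix of the bar operator $\bD$ instead of its columns. For certain orbits $O$, which we call dominant, the row has the closed form
$$
(\bD f)(O,\chi)=q^{-\ell(w_J)}\,\overline{(T_yf)(y\cdot O,y\chi)},\qquad y=w_0w_J .
$$
Here $J$ is read off from $\Lambda(O)$, and the dot is Knop's action of $W$ on $V$. Every $W$-orbit in $V$ contains a dominant orbit, and the Hecke operators produce all other rows from these. Hence the orbit datum determines, by an explicit recursion, the bar operator, the canonical basis, and the characters of all irreducible $(\g,H)$-modules with rational infinitesimal character. No classification of spherical subgroups is used.

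The Hecke module of a spherical subgroup goes back to Knop \cite{Kn} and to Mars and Springer \cite{MS}; for recent work on the associated representations of $W$ see \cite{KS}. The paper \cite{MS} is the closest to ours. It constructs the module, including the twisted case, for all spherical varieties, and recovers the results of \cite{LV1} for symmetric ones. Further algorithms are known for group compactifications \cite{Sp2}, for reductive varieties \cite{BJ2}, and for loop spaces of symmetric varieties \cite{CY}. These, like the general results of \cite{BJ1}, rely on a contracting slice at every orbit. We need one only at the dominant orbits. We know of no earlier algorithm for general $H$.

Several ingredients are borrowed. The contraction principle comes from \cite{KL2,Sp1}. For $H=B$ the formula above is the classical expression of $R$-polynomials through $T_{w_0}$ \cite{KL1}, and for symmetric $H$ a categorical relation between duality and the long intertwining functor appears in \cite{GY}. The connection between Knop's action and tori in stabilizers is due to Ressayre \cite{Re}, and descending induction in the weak order is used in \cite{Bri}.

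Section 2 contains the case-by-case analysis in rank one, the Hecke operators and the dominant orbits. In Section 3 we realize the operators on mixed sheaves. The main results, Theorems \ref{main1} and \ref{main2}, are proved in Section 4. In Section 5 we deduce the character formula and give an example.

\section{Orbits and Hecke operators}

For $x\in G/B$, the solvable group $H_x$ is the semidirect product of a connected unipotent group and a diagonalizable group $A$. We call $A$ a \emph{reductive part} of $H_x$.

\begin{lem}\label{tori}
Let $x,x'\in G/B$ be in relative position $w$, and suppose that a reductive part $A$ of $H_x$ fixes $x'$. Then there is $g\in G$ with $x=gB$, $x'=gwB$ and $A=gD(Hx)g^{-1}$. In particular $w^{-1}(D(Hx))\subseteq D(Hx')$.
\end{lem}

\begin{proof}
The stabilizer of $(x,x')$ in $G$ is connected and solvable, and contains a maximal torus of $G$. So $A$ lies in a maximal torus of $G$ which fixes both points. Choose $g$ with $x=gB$ such that this torus is $gTg^{-1}$.
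\end{proof}

Fix $s\in S$, put $\alpha=\alpha_s$, and let $C$ be an $s$-line. The $H$-orbits which meet $C$ cut out the orbits of the stabilizer of $C$ in $H$. The image $\Gamma$ of this stabilizer in $\mathrm{Aut}(C)=\mathrm{PGL}_2$ therefore has an open orbit. The points outside that orbit are called \emph{special}. An element acting trivially on $C$ has the same image in $T$ for all points of $C$, and this image lies in $\ker\alpha$. As in \cite{RS,Kn}, four cases occur.

\smallskip
\emph{Case G.} $\Gamma=\mathrm{PGL}_2$. One orbit $O$ meets $C$, and $s\Lambda(O)=\Lambda(O)$ by Lemma \ref{tori}.

\smallskip
\emph{Case U.} $\Gamma$ lies between a Borel subgroup and its unipotent radical. There is one special point, with orbit $O$, and the other points lie in an orbit $O'$. Applying Lemma \ref{tori} in both directions gives $\Lambda(O')=s\Lambda(O)$.

\smallskip
\emph{Case T.} $\Gamma$ is a torus. There are two special points, in distinct orbits $O_1,O_2$, and the other points lie in an orbit $O'$. By Lemma \ref{tori}, $\Lambda(O_2)=s\Lambda(O_1)$. The character $\alpha$ is surjective on $D(O_i)$, and $D(O')=D(O_i)\cap\ker\alpha$. Thus $\Lambda(O')=\Lambda(O_i)\oplus\Z\alpha$, which is $s$-stable.

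\smallskip
\emph{Case N.} $\Gamma$ is the normalizer of a torus. The two special points lie in one orbit $O$, and the other points in an orbit $O'$. The stabilizer of a non-special point acts on $C$ through an involution which exchanges the special points. Hence $D(O)\cap\ker\alpha=D(O')\cap\ker\alpha$ has index $2$ in $D(O')$, and
$$
\Lambda^+:=\Lambda(O)\oplus\Z\alpha=\Lambda(O')+\Z\alpha
$$
contains $\Lambda(O')$ with index $2$. By Lemma \ref{tori}, $s$ preserves $\Lambda(O)$ and $\Lambda(O')$. It acts trivially on $\Lambda(O)$, because $\Lambda(O)\cap\Z\alpha=0$.

\smallskip
The orbit datum distinguishes these cases. Let $s$ act on $V$ by exchanging $O,O'$ in Case U, exchanging $O_1,O_2$ in Case T, and fixing all other orbits. Knop \cite{Kn} proved that this extends to an action of $W$, written $w\cdot O$. By the above,
\begin{equation}\label{equiv}
\Lambda(w\cdot O)=w\Lambda(O).
\end{equation}

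\textbf{From now on we fix an integer $n\geq1$.} It will be the denominator of the infinitesimal character. Put
$$
D_n(O):=\{t\in T\mid t^n\in D(O)\},\qquad
\Xi(O):=\bigl(\Q\Lambda(O)\cap\tfrac1n\Lambda\bigr)/\Lambda(O).
$$
The map $\chi\mapsto n\chi$ identifies $\Xi(O)$ with the character group of $\pi_0(D_n(O))$. A \emph{parameter} is a pair $\gamma=(O,\chi)$ with $\chi\in\Xi(O)$, and we set $d(\gamma):=\dim O$. We put $e_s(\chi):=1$ if $\langle\chi,\alpha_s^\vee\rangle\in\Z$, and $e_s(\chi):=0$ otherwise.

Inclusions of lattices induce restriction of characters. In Case T this embeds $\Xi(O_i)$ in $\Xi(O')$. In Case N define $\Xi^+$ from $\Lambda^+$ in the same way. Then $\Xi(O)\subseteq\Xi^+$, and there is a surjection $\Xi(O')\to\Xi^+$, $\chi\mapsto\chi^+$, with kernel $\{0,\alpha\}$.

Let $\A:=\Z[v,v^{-1}]$, with $q:=v^2$ and $\bar v:=v^{-1}$. Let $M$ be the $\A$-module of functions from the finite set of parameters to $\A$, and let $a_\gamma\in M$ be the characteristic function of $\gamma$.

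\begin{dfn}\label{hecke}
The operator $T_s$ on $M$ is given in the four cases by
\begin{align*}
(T_sf)(O,\chi)&=qf(O,s\chi),\tag{G}\\
(T_sf)(O,\chi)&=qf(O',s\chi),\tag{U1}\\
(T_sf)(O',\chi)&=f(O,s\chi)+(q-1)e_s(\chi)f(O',\chi),\tag{U2}\\
(T_sf)(O_i,\chi)&=f(O_{3-i},s\chi)+(q-1)f(O',s\chi),\tag{T1}\\
(T_sf)(O',\chi)&=f(O_1,s\chi)+f(O_2,s\chi)+c\,f(O',s\chi),\tag{T2}\\
(T_sf)(O,\chi)&=f(O,\chi)+(q-1)\textstyle\sum_{\psi^+=\chi}f(O',\psi),\tag{N1}\\
(T_sf)(O',\chi)&=f(O,\chi^+)+(q-1)f(O',\chi)-f(O',\chi+\alpha),\tag{N2}\\
(T_sf)(O',\chi)&=c'f(O',s\chi+\alpha).\tag{N3}
\end{align*}
In (T2), $f(O_i,s\chi)$ means $0$ unless $s\chi\in\Xi(O_i)$. We set $c=q-2$ if $\chi$ lies in both $\Xi(O_1)$ and $\Xi(O_2)$, $c=v$ if it lies in neither and $e_s(\chi)=0$, and $c=-1$ otherwise. Formula (N2) applies if $\chi^+\in\Xi(O)$. Otherwise (N3) applies, with $c'=-1$ if $e_s(\chi)=1$ and $c'=v$ if $e_s(\chi)=0$.
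\end{dfn}

These are the operators of \cite{MS} with only the weights retained; we derive them in Proposition \ref{formulas}. For $w\in W$ let $T_w$ be the product of the $T_s$ along a fixed reduced expression. We regard $e_s$ as a multiplication operator on $M$ and put
$$
T_s^-:=q^{-1}T_s+(q^{-1}-1)e_s .
$$

\begin{dfn}\label{dominant}
For $O\in V$ let $J(O):=\{s\in S\mid\alpha_s\in\Q\Lambda(O)\}$. We call $O$ \emph{dominant} if
\begin{enumerate}
\item some cocharacter $\nu$ of $T$ is orthogonal to $\Lambda(O)$ and satisfies $\langle\alpha_s,\nu\rangle>0$ for all $s\notin J(O)$;
\item no $s\in J(O)$ raises $O$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{exist}
Every $W$-orbit in $V$ contains a dominant orbit.
\end{lem}

\begin{proof}
Let $O\in V$. Choose $\nu$ orthogonal to $\Lambda(O)$ and to no root outside $\Q\Lambda(O)$, and choose $w$ such that $w\nu$ is dominant. By (\ref{equiv}), $w\cdot O$ satisfies (1).

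Now let $O$ have maximal dimension among the members of its $W$-orbit which satisfy (1). Suppose that $s\in J(O)$ raises $O$. Since $\alpha_s\in\Q\Lambda(O)$, Cases T and N are excluded. So we are in Case U, and $s\cdot O$ has larger dimension. But $\Q\Lambda(s\cdot O)=s\Q\Lambda(O)=\Q\Lambda(O)$, so $s\cdot O$ also satisfies (1), a contradiction.
\end{proof}

\begin{prop}\label{rows}
Let $\bD:M\to M$ be an antilinear map with $T_s\bD=\bD T_s^-$ for all $s\in S$. Then $\bD$ is determined by its rows $f\mapsto(\bD f)(O,\chi)$ with $O$ dominant.
\end{prop}

\begin{proof}
Apply (U1), (U2) and (T1) to $\bD f$. In Case U we get
\begin{align}
(\bD f)(O',s\chi)&=q^{-1}(\bD T_s^-f)(O,\chi),\label{r1}\\
(\bD f)(O,s\chi)&=(\bD T_s^-f)(O',\chi)-(q-1)e_s(\chi)(\bD f)(O',\chi),\label{r2}
\end{align}
and in Case T we get
\begin{equation}\label{r3}
(\bD f)(O_{3-i},s\chi)=(\bD T_s^-f)(O_i,\chi)-(q-1)(\bD f)(O',s\chi).
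\end{equation}
In (\ref{r3}) the rank of $O'$ exceeds that of $O_i$. Thus, for any $O$, the rows at $s\cdot O$ are determined by the rows at $O$ and at orbits of larger rank. The claim follows from Lemma \ref{exist} by descending induction on the rank.
\end{proof}

\section{Mixed sheaves}

In this section we identify $M$ and the $T_s$ with classes of sheaves and functors on them. Let $H\times T$ act on $G/U$ by $(h,t)\,gU=hgt^{-n}U$. The orbits are the preimages $\widetilde O$ of the $O\in V$. Suppose that $gB\in O$ and that $gD(O)g^{-1}$ is a reductive part of $H_{gB}$. Then
\begin{equation}\label{stab}
A_g:=\{(gt^ng^{-1},t)\mid t\in D_n(O)\}
\end{equation}
has the same component group as the stabilizer of $gU$. So the irreducible equivariant local systems on $\widetilde O$ are rank one systems $\cL_\chi$ with finite monodromy, indexed by $\chi\in\Xi(O)$.

Let $K$ be a cyclotomic field containing the $n$-th roots of unity and the values of all these characters. Let $\cD$ be the bounded $(H\times T)$-equivariant derived category of mixed Hodge modules on $G/U$ with an action of $K$. We use the six operations and the theory of weights \cite{Sa,Tu}. The $n$-torsion of $T$ acts trivially on $G/U$, so $\cD=\bigoplus\cD_\lambda$ over $\lambda\in\frac1n\Lambda/\Lambda$. For $F\in\cD$ define $[F]\in M$ by
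$$
[F](O,\chi):=\sum_{i,k}(-1)^{i+k}\dim_K\bigl(\mathrm{Gr}^W_kH^i(F_{gU})\bigr)_\chi\,v^k\qquad(gB\in O),
$$
where the subscript denotes the isotypic component. This is additive on distinguished triangles.

Give $\cL_\chi$ weight $0$, and for $\gamma=(O,\chi)$ let $\Delta_\gamma$ be its extension by zero. Then $[\Delta_\gamma]=a_\gamma$. By equivariance, every object of $\cD$ is an iterated extension of shifts of objects $\Delta_\gamma\otimes_K E$, with $E$ a mixed Hodge structure.

Let $\VD$ be Verdier duality, followed by $[-2\dim T](-\dim T)$ and by complex conjugation on $K$. It preserves each $\cD_\lambda$. Let $\bD$ be the antilinear map on $M$ with $\bD a_\gamma=[\VD\Delta_\gamma]$. Then $[\VD F]=\bD[F]$ for all $F$. In particular $\bD^2=1$, and
\begin{equation}\label{tri}
\bD a_\delta\in q^{-d(\delta)}a_\delta+\sum_{d(\gamma)<d(\delta)}\A a_\gamma .
\end{equation}

Choose a representative $\dot s$ of $s$ in its root subgroup $\mathrm{SL}_2$, and put
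$$
Y_s:=\{(gU,g'U)\mid g^{-1}g'\in U\dot sU\}.
$$
The projections $p_1,p_2$ to $G/U$ are affine line bundles. Let $(h,t)$ act on $Y_s$ as $(h,t)$ on the first factor and as $(h,s(t))$ on the second. We obtain a functor $\sT_s:=p_{1!}p_2^*$ on $\cD$. The next lemma is standard.

\begin{lem}\label{theta}
There is a functor $\Theta_s$ on $\cD$ which preserves purity of weight $0$ and satisfies $\VD\Theta_s\cong\Theta_s\VD[2](1)$, with the following property. Let $F\in\cD_\lambda$. If $e_s(\lambda)=1$ there is a distinguished triangle $\sT_sF\to\Theta_sF\to F\to$, and if $e_s(\lambda)=0$ then $\Theta_sF=\sT_sF$.
\end{lem}

\begin{proof}
Put $X_s:=G/U\alpha_s^\vee(\Gm)$. Then $G/U\to X_s$ is a $\Gm$-torsor, and $X_s\to G/[P_s,P_s]$ is a $\mathbb P^1$-bundle. Let $\overline Y_s$ be the fibre product of $G/U$ and $X_s$ over $G/[P_s,P_s]$, with projections $\bar p_1,\bar p_2$. The variety $Y_s$ embeds in it as the complement of the diagonal section $\Sigma\cong G/U$. The map $\bar p_1$ is proper, and $\bar p_2$ and $\bar p_2|_\Sigma$ are smooth.

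If $e_s(\lambda)=1$, then $F$ descends to a complex $F_0$ on $X_s$, equivariant for $H\times(T/\alpha_s^\vee(\Gm))$. Note that $s$ acts trivially on $T/\alpha_s^\vee(\Gm)$. Put $\Theta_sF:=\bar p_{1*}\bar p_2^*F_0$. The triangle comes from $\overline Y_s=Y_s\sqcup\Sigma$. The other assertions follow from the properness of $\bar p_1$ and the smoothness of $\bar p_2$.

For any $\lambda$, in a local trivialization of the torsor we have $F\cong F_0\boxtimes\mathcal K$. Here $\mathcal K$ is a rank one local system on $\Gm$, trivial exactly when $e_s(\lambda)=1$. Near $\Sigma$ this gives
\begin{equation}\label{local}
p_2^*F\cong\bar p_2^*F_0\otimes z^*\mathcal K^{\pm1},
\end{equation}
where $z$ is a local equation of $\Sigma$. The map $(\bar p_2,z)$ is smooth along $\Sigma$. So if $e_s(\lambda)=0$, the $!$- and $*$-extensions of $p_2^*F$ to $\overline Y_s$ agree. Then $\sT_sF=p_{1*}p_2^*F$, which gives the assertions on purity and duality.
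\end{proof}

\begin{prop}\label{formulas}
For all $F\in\cD$ we have $[\sT_sF]=T_s[F]$. Moreover $T_s\bD=\bD T_s^-$.
\end{prop}

\begin{proof}
Take $x=gB$ with $g$ as in (\ref{stab}), and let $C$ be the $s$-line through $x$. The stalk of $\sT_sF$ at $gU$ is the compactly supported cohomology of $F$ on the affine line $gU\dot sU/U$, which we identify with $C\setminus\{x\}$. An element $(h,t)\in A_g$ acts on this line by the scalar $\alpha(t)^n$. At a fixed point it acts on the stalk of $F$ as $(h,s(t))$. Hence it acts on the stalk of $\cL_\psi$ there by the character $s\psi$.

We may assume that $F$ is the extension by zero of some $\cL_\psi$. The special points of $C\setminus\{x\}$ give the terms of Definition \ref{hecke} which involve the orbits $O$ or $O_i$ in Cases U, T and N. In (N2) the two special points are exchanged by $A_g$, so they give an induced character. It remains to compute $H_c^*(C^\circ,\cL_\psi)$, where $C^\circ$ is the set of non-special points of $C\setminus\{x\}$. If $x$ is not special, then by (\ref{local}) the monodromy around $x$ is trivial exactly when $e_s(\psi)=1$.

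In (G) and (U1), $C^\circ$ is an affine line, and we get $q$ times the character $s\psi$.

In (U2), $C^\circ\cong\Gm$, and the cohomology vanishes if $e_s(\psi)=0$. If $e_s(\psi)=1$, the affine line $C^\circ\cup\{x\}$ contributes $q$ times $\psi$ to $\Theta_sF$. By the triangle in Lemma \ref{theta} we get $q-1$ times $\psi$.

In (T1) and (N1), the identity component of $A_g$ acts transitively on $C^\circ\cong\Gm$. The local system corresponds to the character $s\psi$ of the isotropy group $\{\alpha(t)^n=1\}$. Its monodromy is trivial exactly when this character extends to $\pi_0(A_g)$. In that case the extension is unique and we get $q-1$ times it; otherwise we get $0$. This proves both formulas. It also shows that the monodromy of $\cL_\psi$ around a special point is trivial exactly when $\psi\in\Xi(O_i)$ in Case T, where $O_i$ is the orbit of that point, and exactly when $\psi^+\in\Xi(O)$ in Case N.

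In the remaining formulas $C^\circ$ is a sphere with three punctures. The number of trivial local monodromies is three, one or zero. If it is three, $H^2_c$ has dimension $1$ and weight $2$, while $H^1_c$ has dimension $2$ and weight $0$. Otherwise only $H^1_c$ is nonzero, of dimension $1$, and its weight is $0$ or $1$ respectively. In Case T the group $A_g$ fixes $C$ pointwise, and (T2) follows.

In Case N the group $A_g$ acts on $C^\circ$ through an involution with one fixed point. The quotient of the complement of this point has Euler characteristic $-1$. So the equivariant Euler characteristic is the character $s\psi$, minus the sum of the characters $s\psi$ and $s\psi+\alpha$. This proves (N3). If $\psi^+\in\Xi(O)$, then $\psi$ is represented by $\mu$ or $\mu+\alpha$ with $\mu\in\Q\Lambda(O)$, so $s\psi=\psi$. Then $H^2_c$ affords $\psi$, and hence $H^1_c$ affords $\psi$ and $\psi+\alpha$. This proves (N2).

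Finally, $\Theta_s$ induces $T_s+e_s$ on $M$. So $\bD(T_s+e_s)=q^{-1}(T_s+e_s)\bD$ by Lemma \ref{theta}. Since $\bD$ commutes with $e_s$ and $T_s^-=q^{-1}(T_s+e_s)-e_s$, we obtain $\bD T_s^-=T_s\bD$.
\end{proof}

\section{The bar operator and the canonical basis}

In this section we compute the rows of $\bD$ at dominant orbits and prove the main theorems. We use the following contraction principle \cite{Sp1,Bra}. Let $\Gm$ act on $E\times Z$, trivially on the variety $Z$ and with strictly positive weights on the vector space $E$. Let $i:Z\to E\times Z$ be the zero section and $p$ the projection to $Z$. Then the natural map $i^!F\to p_!F$ is an isomorphism for every $\Gm$-equivariant constructible complex $F$.

\begin{lem}\label{key}
Let $O$ be dominant, $J=J(O)$ and $y=w_0w_J$. Then for all $f\in M$ and $\chi\in\Xi(O)$,
\begin{equation}\label{extra}
(\bD f)(O,\chi)=q^{-\ell(w_J)}\,\overline{(T_yf)(y\cdot O,y\chi)} .
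\end{equation}
\end{lem}

\begin{proof}
Both sides are antilinear in $f$, so we may take $f=[F]$. Choose $x=gB\in O$ with $g$ as in (\ref{stab}), and $\nu$ as in Definition \ref{dominant}. Then $\nu(\Gm)\subseteq D(O)$, and $\nu$ is central in the Levi subgroup of $P_J$ containing $T$.

\smallskip
\emph{Step 1.} Let $Z:=gP_J/B$. No $s\in J$ raises $O$, so the closure of $O\cap Z$ is a union of $s$-lines for each $s\in J$. Any two points of $Z$ are joined by a chain of such lines. Hence $O\cap Z$ is dense, and therefore open, in $Z$. Consequently $\widetilde O$ meets $\widetilde Z:=gP_J/U$ in an open subset. The variety $\widetilde Z$ is smooth of dimension $\ell(w_J)+\dim T$.

\smallskip
\emph{Step 2.} Let $N$ be the unipotent radical of the parabolic subgroup opposite to $P_J$. The open subset $gNP_J/U$ of $G/U$ is isomorphic to $N\times\widetilde Z$. Let $i$ be the inclusion of $\widetilde Z$ in it and $p$ the projection; both maps are $A_g$-equivariant. The one-parameter subgroup $z\mapsto(g\nu(z)^{-n}g^{-1},\nu(z)^{-1})$ of $A_g$ fixes $\widetilde Z$ pointwise and acts on $N\cong\mathrm{Lie}\,N$ with positive weights. So $i^!F\cong p_!F$, compatibly with the Hodge structures and with the action of $A_g$.

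Verdier duality exchanges $i^!$ and $i^*$. By Step 1, $i^*\VD F$ has locally constant cohomology near $gU$. For such complexes on the smooth variety $\widetilde Z$, Verdier duality is pointwise duality followed by $[2\dim\widetilde Z](\dim\widetilde Z)$. Therefore
\begin{equation}\label{costalk}
(\VD F)_{gU}\cong R\Gamma_c(gNU/U,F)^\dagger\,[2\ell(w_J)](\ell(w_J)).
\end{equation}
Here $\dagger$ is the conjugate dual. It negates degrees and weights and preserves the characters of $\pi_0(A_g)$.

\smallskip
\emph{Step 3.} Let $y=s_k\cdots s_1$ be the chosen reduced expression. Put $\dot y:=\dot s_k\cdots\dot s_1$ and $\sT_y:=\sT_{s_k}\cdots\sT_{s_1}$. By the Bruhat decomposition, the stalk of $\sT_yF$ at a point $g'U$ is $R\Gamma_c(g'U\dot yU/U,F)$. Take $g'=g\dot y^{-1}$. The positive roots made negative by $y$ are those outside the span of $\{\alpha_s\mid s\in J\}$. Hence $\dot y^{-1}U\dot yU=NU$, and
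\begin{equation}\label{cell}
R\Gamma_c(gNU/U,F)=(\sT_yF)_{g\dot y^{-1}U}.
\end{equation}
The action of $(h,t)\in A_g$ on the left corresponds to that of $(h,y(t))$ on the right.

\smallskip
\emph{Step 4.} We claim that $gy^{-1}B\in y\cdot O$. Put $x_j:=gs_1\cdots s_jB$. The torus $gTg^{-1}$ acts on the $s_j$-line through $x_{j-1}$ and $x_j$ by the root $\beta_j=s_1\cdots s_{j-1}\alpha_{s_j}$. This is a positive root made negative by $y$, so $\langle\beta_j,\nu\rangle>0$. Thus the connected subgroup $g\nu(\Gm)g^{-1}$ of $H$ has exactly the two fixed points $x_{j-1},x_j$ on this line. Every special point is one of them. In each of the four cases this means that $Hx_j=s_j\cdot Hx_{j-1}$, and the claim follows.

\smallskip
By (\ref{equiv}) and Step 4, the $\chi$-component of (\ref{cell}) has class $[\sT_yF](y\cdot O,y\chi)$. Now (\ref{extra}) follows from (\ref{costalk}) and Proposition \ref{formulas}.
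\end{proof}

\begin{thm}\label{main1}
Let $H$ be any spherical subgroup of $G$. There is exactly one antilinear map $\bD:M\to M$ which satisfies $T_s\bD=\bD T_s^-$ for all $s\in S$ and satisfies (\ref{extra}) for all dominant orbits. It is an involution, it is triangular as in (\ref{tri}), and it is the map induced by Verdier duality. Its matrix is computed from the orbit datum by (\ref{extra}) and (\ref{r1})--(\ref{r3}).
\end{thm}

\begin{proof}
The map $\bD$ of Section 3 has both properties, by Proposition \ref{formulas} and Lemma \ref{key}. Uniqueness and the last assertion are Proposition \ref{rows} and its proof.
\end{proof}

The next lemma is needed only to separate the cohomological degrees in Theorem \ref{main2}. The character formula does not depend on it.

\begin{lem}\label{pure}
If $F\in\cD$ is pure of weight $0$, then each stalk of its $i$-th cohomology sheaf is pure of weight $i$.
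\end{lem}

\begin{proof}
These stalks have weights at most $i$. We prove the opposite bound on $\widetilde O$, for all $F$ at once, by induction on the codimension of $O$. On the open orbit $F$ has locally constant cohomology, and the claim is clear.

Otherwise some $s$ raises $O$, by Step 1 above with $J=S$. We may assume that $F\in\cD_\lambda$. Choose an $s$-line meeting $O$ and a non-special point $x'$ on it. The stalk of $\Theta_sF$ over $x'$ is $R\Gamma_c(C',F)$. Here $C'$ is the line minus $x'$ if $e_s(\lambda)=0$. If $e_s(\lambda)=1$ it is the whole line, and $F$ stands for the descended complex. Let $C''$ be the set of non-special points of $C'$. There is an exact sequence
$$
H^i_c(C',F)\longrightarrow\bigoplus_{x\ \mathrm{special}}H^i(F_x)\longrightarrow H_c^{i+1}(C'',F).
$$
The first term is pure of weight $i$, by induction applied to $\Theta_sF$. Also by induction, the $j$-th cohomology sheaf of $F$ on $C''$ is a sum of sheaves $\cL_\psi\otimes E$ with $E$ pure of weight $j$. On the affine curve $C''$ we have $H^0_c(\cL_\psi)=0$, while $H^1_c(\cL_\psi)$ has weights at least $0$ and $H^2_c(\cL_\psi)$ has weight $2$. So the last term has weights at least $i$, and hence so does the middle term.
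\end{proof}

For $\delta=(O,\chi)$ let $\IC_\delta$ be the intersection complex of the closure of $\widetilde O$, shifted so that its restriction to $\widetilde O$ is $\cL_\chi$ in degree $0$.

\begin{thm}\label{main2}
Let $H$ be any spherical subgroup of $G$ and $\delta$ a parameter.
\begin{enumerate}
\item There is a unique $C_\delta=\sum_\gamma P_{\gamma,\delta}a_\gamma\in M$ such that $\bD C_\delta=q^{-d(\delta)}C_\delta$, $P_{\delta,\delta}=1$, and $\deg_vP_{\gamma,\delta}<d(\delta)-d(\gamma)$ for $\gamma\neq\delta$. It equals $[\IC_\delta]$.
\item For $\gamma\neq\delta$, $P_{\gamma,\delta}$ is the sum of the terms of degree less than $d(\delta)-d(\gamma)$ in
$$
q^{d(\delta)}\sum_{d(\eta)>d(\gamma)}(\bD a_\eta)(\gamma)\,\overline{P_{\eta,\delta}} .
$$
Hence all $P_{\gamma,\delta}$ are computed recursively from the orbit datum.
\item If $\gamma=(O,\chi)$ and $gB\in O$, then
$$
P_{\gamma,\delta}=\sum_i\dim_K H^i\bigl((\IC_\delta)_{gU}\bigr)_\chi\,v^i .
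$$
In particular $P_{\gamma,\delta}\in\N[v]$. If $n=1$, then $P_{\gamma,\delta}\in\N[q]$.
\end{enumerate}
\end{thm}

\begin{proof}
The complex $\IC_\delta$ is pure of weight $0$, and $\VD\IC_\delta\cong\IC_\delta[2d(\delta)](d(\delta))$. Over a boundary orbit $O$ its stalks lie in degrees less than $d(\delta)-\dim O$, and their weights are at most their degrees. So $[\IC_\delta]$ has the properties in (1).

Conversely, let $C_\delta$ have these properties. Evaluating $\bD C_\delta=q^{-d(\delta)}C_\delta$ at $\gamma$ and using (\ref{tri}), we see that the sum in (2) equals
$$
P_{\gamma,\delta}-q^{d(\delta)-d(\gamma)}\overline{P_{\gamma,\delta}} .
$$
For $\gamma\ne\delta$ the first term involves only degrees below $d(\delta)-d(\gamma)$, and the second only degrees above it. This proves (2), and uniqueness follows by descending induction on $d(\gamma)$.

The formula in (3) follows from Lemma \ref{pure}. If $n=1$, then $e_s$ is identically $1$, so the coefficient $v$ does not occur in Definition \ref{hecke}. By Theorem \ref{main1} the matrix of $\bD$ then has entries in $\Z[q,q^{-1}]$, and by (2) so does $(P_{\gamma,\delta})$.
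\end{proof}

\section{An application}

We now translate Theorem \ref{main2} into representation theory. Let $\rho$ be the half sum of the positive roots. Let $\mu\in\frac1n\Lambda$ be such that $\langle\mu+\rho,\beta^\vee\rangle\geq0$ for all positive roots $\beta$. Every rational infinitesimal character has the form $\mu+\rho$ for some such $n$ and $\mu$.

We recall the localization theorem of Beilinson and Bernstein, combined with the Riemann--Hilbert correspondence \cite{BB1,BB2}. Consider the $(H\times T)$-equivariant complex perverse sheaves on $G/U$ on which the $n$-torsion of $T$ acts by $n\mu$. With the usual sign conventions, there is an exact functor from these to the $(\g,H)$-modules of finite length with infinitesimal character $\mu+\rho$. It is an equivalence if $\mu+\rho$ is regular. In general it sends each simple object to an irreducible module or to zero, and each irreducible module comes from exactly one simple object.

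The relevant parameters are the $\gamma=(O,\chi)$ with $\chi\equiv\mu\pmod\Lambda$. The inclusion of $\widetilde O$ is affine, because the corresponding $B$-orbit in $H\backslash G$ is an affine variety. So $\Delta_\gamma[\dim\widetilde O]$ is perverse. Let $\mathsf M_\gamma$ be the corresponding standard module, and $\mathsf L_\gamma$ the module corresponding to $\IC_\gamma[\dim\widetilde O]$.

\begin{cor}\label{char}
For every spherical subgroup $H$ and every rational infinitesimal character, we have
$$
[\mathsf L_\delta]=\sum_\gamma(-1)^{d(\delta)-d(\gamma)}\,P_{\gamma,\delta}\big|_{v=-1}\,[\mathsf M_\gamma]
$$
in the Grothendieck group of $(\g,H)$-modules. In particular, these coefficients depend only on the orbit datum, and are computed by Theorems \ref{main1} and \ref{main2}.
\end{cor}

\begin{proof}
At $v=-1$, the value $[F](\gamma)$ is the Euler characteristic of the $\gamma$-component of the stalk of $F$. This is the coefficient of $\Delta_\gamma$ in the class of the underlying complex of sheaves. Take $F=\IC_\delta$, shift, and apply the exact functor above.
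\end{proof}

\begin{exa}\label{luna}
The following subgroup is due to Luna; see \cite[Section 1]{Bri}. Let $G=\mathrm{SL}_2^m$ with $m\geq2$, and let $H$ consist of the tuples $\left(\begin{smallmatrix}t&u_i\\0&t^{-1}\end{smallmatrix}\right)_{1\le i\le m}$ with $\sum u_i=0$. Take $n=1$. Besides the open orbit, $(\mathbb P^1)^m$ contains the hyperplane $O_\emptyset=\{\sum z_i=0\}\subset\mathbb A^m$ and, for nonempty $I\subseteq\{1,\dots,m\}$, the orbits
$$
O_I=\{z\mid z_i=\infty\text{ exactly for }i\in I\}.
$$
Every $s$ raises $O_\emptyset$. So $O_\emptyset$ is minimal in the weak order, although it is not closed.

The point $O_{\{1,\dots,m\}}$ is dominant with $J=\emptyset$, and $w_0$ sends it to $O_\emptyset$. Let $P_m$ be the polynomial attached to this pair of orbits, and put $P_1=0$. Slicing by $z_j=0$ for $j\notin I$ shows that the polynomial attached to $(O_I,O_\emptyset)$ is $P_{|I|}$. The cell in (\ref{cell}) is the set where all $z_i\neq0$, so (\ref{extra}) becomes
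$$
q^{m-1}\overline{P_m}=\frac{(q-1)^m+(-1)^m(q-1)}{q}+\sum_{k=2}^m\binom mk(q-1)^{m-k}P_k .
$$
This gives $P_2=P_3=1$ and $P_4=1+2q$. It is the recursion of \cite{EPW} for the Kazhdan--Lusztig polynomial of the uniform matroid of rank $m-1$ on $m$ elements. All ordinary Kazhdan--Lusztig polynomials of $W=(\Z/2)^m$ are $0$ or $1$.
\end{exa}

\begin{rem}
1) We take the orbit datum as given, just as \cite{LV1} takes the orbits of a symmetric subgroup as given. We do not address the problem of listing the orbits from the spherical roots and colours of $G/H$.

2) Rationality of $\mu$ is used to equip the local systems with Hodge structures. We expect the same formulas to hold for arbitrary complex $\mu$, but we do not prove this here.
\end{rem}

\end{document}
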